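\documentclass{amsart}

\usepackage{microtype}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{tikz-cd}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\ot}{\otimes}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\k}{\Bbbk}
\newcommand{\sym}{\mathbb{S}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\UM}{\mathrm{U}(\mathcal{M})}
\newcommand{\Com}{\mathcal{C}om}
\newcommand{\Fin}{\mathsf{Fin}}
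\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Ch}{\mathsf{Ch}}
\newcommand{\Mon}{\mathsf{Mon}}
\newcommand{\cCAlg}{\mathsf{cCAlg}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Oinf}{\Omega^\infty}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\chains}{N}
\DeclareMathOperator*{\colim}{colim}

\title[Adams' cobar construction as a complete invariant]{Adams' cobar construction as a complete invariant of homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Adams' cobar construction, with the monoidal $E_\infty$-coalgebra structure defined by Medina-Mardones and Rivera, determines the weak homotopy type of every path-connected space.
We compute the maps between these models over the integers.
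We also construct a commutative ring over which the model is fully faithful on spaces with finitely generated higher homotopy groups, and show that no ring achieves this for all spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much of a space can be read from its singular chains depends on the structure these are given.
Mandell \cite{Man06} proved that the integral $E_\infty$-structure determines the homotopy type of a nilpotent space of finite type.
To reach arbitrary fundamental groups it is natural to pass to the based loop space, whose components are always nilpotent.
The finiteness hypothesis is then lost, even for finite complexes: the components of $\Omega(S^1 \vee S^2)$ have first homology of infinite rank.

Adams \cite{Ada56} modeled the chains on the loop space of a pointed space $X$ by the cobar construction on its singular chains, which we denote $\Ad_\k(X)$ when the coefficients lie in a commutative ring $\k$.
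Baues \cite{Bau98} gave this model a compatible coproduct.
Medina-Mardones and Rivera \cite{MR} extended the coproduct to a monoidal coalgebra structure over the $E_\infty$-operad $\UM$, and proved that Adams' map
\[
\theta \colon \Ad_\k(X) \to \mathrm{S}^\square(\Omega X; \k)
\]
to the cubical singular chains of the loop space is a quasi-isomorphism of monoidal $\UM$-coalgebras.
Their theorem leaves open how much of $\Omega X$ this structure retains.

Our first contribution is to show that it retains the entire homotopy type of $X$.
We write $\Ad = \Ad_\Z$.

\begin{theorem*}
Two path-connected pointed spaces $X$ and $Y$ are weakly equivalent if and only if $\Ad(X)$ and $\Ad(Y)$ are connected by a zig-zag of quasi-isomorphisms of flat monoidal $\UM$-coalgebras.
\end{theorem*}

Flatness of the intermediate terms is the usual convention making tensor products homotopy invariant.
No condition is imposed on the spaces.

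We deduce this from a description of all maps between Adams models, regarded as monoids in the $\infty$-category of $E_\infty$-coalgebras.
Let $\overline{Y}$ be the space obtained from $Y$ by keeping its fundamental group and completing its universal cover at all primes, and let $L$ denote the free loop space.

\begin{theorem*}
For path-connected pointed spaces $X$ and $Y$ there is a natural equivalence
\[
\Map\big(\Ad(X), \Ad(Y)\big) \simeq \Map_*\big(X,\, Y \times_{\overline{Y}} L\overline{Y}\big).
\]
Projecting to $Y$ retracts this space onto $\Map_*(X,Y)$, without changing the map induced on loop space homology.
\end{theorem*}

Over the integers the model is therefore faithful but not full.
Our second contribution concerns the extent to which other coefficients repair this.

\begin{theorem*}
There is a torsion-free commutative ring $\Lambda$ such that
\[
\Map_*(X,Y) \to \Map\big(\Ad_\Lambda(X), \Ad_\Lambda(Y)\big)
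\]
is an equivalence for all path-connected pointed $X$ and $Y$ with $\pi_n(Y)$ finitely generated for $n \geq 2$.
There is no commutative ring for which this holds for all $Y$.
\end{theorem*}

For such $Y$, the monoid $\Omega Y$ is thus recovered as the space of group-like elements of $\Ad_\Lambda(Y)$.
The ring $\Lambda$ is built by transfinite induction.

The main step behind these results is the computation of the space of coalgebra maps $\Z \to \Z[Y]$ for an arbitrary nilpotent space $Y$ (Theorem~\ref{t:integral}).
It removes the finite type hypothesis from the chain version of Mandell's theorem (Corollary~\ref{c:mandell}), a possibility raised in the introduction of \cite{Man06}.
It also proves, for flat coalgebras, the conjecture of Rivera, Wierstra and Zeinalian \cite{RWZ} that the simplicial coalgebra of integral chains determines the homotopy type (Corollary~\ref{c:rwz}).

\subsection*{Related work}

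For cochains on nilpotent spaces of finite type, the appearance of the free loop space of the completion is due to Mandell \cite{Man06}, as is the strategy of using the arithmetic square.
Bachmann and Burklund \cite{BB} removed the finiteness hypothesis from his $p$-adic theorem \cite{Man01}, and Riedel \cite{Rie} lifted their result to Witt vectors.
We use both results.
The rational theory goes back to Quillen \cite{Qui69}.
What we add is the gluing of these pieces.
Rationalized completion is only lax monoidal, so a completed coalgebra has no evident rationalization.
We define group-like elements with lax monoidal coefficients, compute them, and obtain the gluing homotopy from the Yoneda lemma.
Our use of cross-effects to handle groups of infinite rank is analogous to the use of polynomial functors in \cite{BB}.

Rivera, Wierstra and Zeinalian \cite{RWZ} treat arbitrary fundamental groups over a field, and prove their integral conjecture for projective coalgebras when the universal covers are of finite type.
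They also propose a variant in which the zig-zag runs through arbitrary connected $E_\infty$-coalgebras.
We do not settle that variant, nor the case of non-flat coalgebras.

Fully faithful integral models using other structures are known.
Yuan \cite{Yua23} uses spherical cochains with Frobenius data for finite simply connected spaces, Horel \cite{Hor} uses cosimplicial binomial rings for nilpotent spaces of finite type, and Stelzer \cite{Ste} uses pointed simplicial coalgebras for homology-local spaces.
See also \cite{Ant}.
We know of no earlier example of a coefficient ring over which the $E_\infty$-structure alone is fully faithful on integral homotopy types.

\section{Conventions and preliminaries}

\subsection{Spaces}\label{ss:spaces}

We use the language of $\infty$-categories \cite{HA} and write $\cS$ for the $\infty$-category of spaces.
We set $LY = \Map(S^1, Y)$, with evaluation map $\ev \colon LY \to Y$.
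A space is \textit{nilpotent} if each of its components is, and $\cN \subset \cS$ is the full subcategory of connected nilpotent spaces.

Let $\cD_R$ be the derived $\infty$-category of a ring $R$, and $\cD = \cD_\Z$.
The \textit{completion} of $N \in \cD$ is $N^\wedge = \prod_p \lim_m \Z/p^m \ot N$.
For $Y \in \cN$ we write $Y_\Q$ for its rationalization and $\widehat{Y} = \prod_p Y^\wedge_p$ for its completion.
Disconnected nilpotent spaces are completed one component at a time.
We use the following classical facts \cite{BK72, DDK77, MP12}.
\begin{enumerate}
\item The functors $Y \mapsto Y_\Q$ and $Y \mapsto \widehat{Y}$ take $\cN$ to itself.
They are the localizations with respect to homology with coefficients in $\Q$ and $\bigoplus_p \F_p$.
They preserve finite products, fiber sequences in $\cN$, and connectivity.
They send $K(M,n) = \Oinf \Sigma^n M$, for $n \geq 1$, to $\Oinf(\Q \ot \Sigma^n M)$ and $\Oinf (\Sigma^n M)^\wedge$.
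\item The \textit{arithmetic square} is cartesian: $Y \simeq \widehat{Y} \times_{(\widehat{Y})_\Q} Y_\Q$.
\item Each Postnikov stage of $Y$ is built from a point in finitely many steps, each of which takes the fiber of a map to some $K(M,n)$ with $n \geq 2$.
If the homotopy groups of $Y$ are finitely generated, the groups $M$ can be taken finitely generated.
\item An integral homology isomorphism between nilpotent spaces is an equivalence.
\end{enumerate}

\subsection{Coalgebras}

For a presentably symmetric monoidal $\infty$-category $\cC$, let $\cCAlg(\cC)$ be its $\infty$-category of $E_\infty$-coalgebras.
Colimits in it are computed in $\cC$, the tensor product is its cartesian product, and the unit $\one$ is terminal.
If $\Fin$ denotes the category of finite sets under disjoint union, then $C \mapsto (I \mapsto C^{\ot I})$ identifies $\cCAlg(\cC)$ with the symmetric monoidal functors $\Fin^\op \to \cC$ \cite[\S2.2.4]{HA}.

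The chains functor $R[-] \colon \cS \to \cCAlg(\cD_R)$ preserves finite products and is left adjoint to $\Map(R,-)$.

\subsection{Chains in positive characteristic}

We need two results about $\kappa = \overline{\F}_p$.
Let $\kappa' = \kappa \oplus \Sigma\kappa$ be the split square-zero extension.

\begin{theorem}[Bachmann--Burklund, Riedel]\label{t:p-adic}
Let $Y \in \cN$.
\begin{enumerate}
\item If $Y$ is $p$-complete, then $Y \to \Map_{\cCAlg(\cD_\kappa)}(\kappa, \kappa[Y])$ is an equivalence.
\item Base change along the zero section $\kappa \to \kappa'$ induces an equivalence
\[
\Map_{\cCAlg(\cD_\kappa)}(\kappa, \kappa[Y]) \to \Map_{\cCAlg(\cD_{\kappa'})}(\kappa', \kappa'[Y]).
\]
\end{enumerate}
\end{theorem}

The first statement is a case of \cite[Theorem 1.2]{BB}.
The second follows from \cite[Theorem C]{Rie}, which says that $\kappa[Y]$ is formally \'etale, by mapping the coalgebra $\kappa$ into the equivalence that defines this property.

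\subsection{Adams' model}\label{ss:adams}

Let $\k$ be a commutative ring and $\cO = \UM$ the operad of \cite{Med20, MR}.
It has $\cO(0) = \k$, spanned by the counit $\varepsilon$.
Each $\cO(r)$ is a non-negatively graded complex of free modules, and the augmentation $\cO \to \Com$ is a quasi-isomorphism.
We use the following results of \cite{MR}.
\begin{enumerate}
\item The tensor product of coassociative coalgebras extends to a monoidal structure on $\cO$-coalgebras, with unit $\k$.
\item The normalized chains $\chains$ define a monoidal functor from cubical sets with connections to $\cO$-coalgebras.
\item $\Ad_\k(X)$ is naturally a monoid in $\cO$-coalgebras, and $\theta$ is a natural quasi-isomorphism of such monoids.
Its target is $\chains(\mathrm{Sing}^\square \Omega X)$, where $\Omega X$ is the Moore loop space.
\end{enumerate}
A chain complex is \textit{flat} if tensoring with it preserves quasi-isomorphisms.
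Adams' model and cubical chains are flat, and so is every complex of torsion-free abelian groups when $\k = \Z$.

\section{Group-like elements}

In this section we describe the space of coalgebra maps $R \to R[Y]$ in a way that allows lax monoidal coefficients.
We then reduce its study to Eilenberg--MacLane spaces.

\subsection{Coefficient functors}

Let $R$ be a connective $E_\infty$-algebra over $\Z$.
There is a cartesian square of lax symmetric monoidal functors of $N \in \cD$,
\begin{equation}\label{e:coefficients}
\begin{tikzcd}[row sep=small]
R \ot N \arrow[r] \arrow[d] & (R \ot N)^\wedge \arrow[d] \\
\Q \ot R \ot N \arrow[r] & \Q \ot (R \ot N)^\wedge.
\end{tikzcd}
\end{equation}
We call its corners \textit{coefficient functors}, and say that the two lower ones are \textit{rational}.
A coefficient functor $E$ is exact and preserves connective objects.
Consequently it has the following property.
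\begin{itemize}
\item[$(*)$] If $N$ maps to a tower $\{N_m\}$ and the connectivity of the fiber of $N \to N_m$ tends to infinity, then $E(N) \simeq \lim_m E(N_m)$.
\end{itemize}

\subsection{The space of group-like elements}

Let $\cP$ be the $\infty$-category of lax symmetric monoidal functors $\Fin^\op \to \cS$.
These are the commutative algebras in $\Fun(\Fin^\op, \cS)$ for Day convolution \cite[\S2.2.6]{HA}, and their limits are computed pointwise.
The functor $\Gamma = \Map_\cP(*, -)$ preserves limits.
For a lax symmetric monoidal functor $E \colon \cD \to \cD$ and a space $Y$ we define
\[
P_E(Y) = \big(I \mapsto \Oinf E(\Z[Y^I])\big), \qquad
G_E(Y) = \Gamma P_E(Y), \qquad
U_E(Y) = \Oinf E(\Z[Y]).
\]
Evaluation at a singleton gives a natural map $u \colon G_E \to U_E$.
Since $Y \simeq \Gamma(I \mapsto Y^I)$, the maps $Y^I \to \Oinf E(\Z[Y^I])$ give, for every coefficient functor, a natural map $\eta \colon Y \to G_E(Y)$.

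The construction $G_E$ preserves limits in $E$.
Thus \eqref{e:coefficients} induces a cartesian square, which we denote
\begin{equation}\label{e:fracture}
\begin{tikzcd}[row sep=small]
G_R \arrow[r] \arrow[d] & G_R^\wedge \arrow[d] \\
G_R^\Q \arrow[r] & G_R^{\wedge\Q}.
\end{tikzcd}
\end{equation}
The functors $U_E$ form a cartesian square too, for which we use the same decorations.
We omit the subscript when $R = \Z$.

\begin{lemma}\label{l:basic}
Let $E$ be a coefficient functor.
\begin{enumerate}
\item $G_E$ preserves finite products.
\item $G_R(Y) \simeq \Map_{\cCAlg(\cD_R)}(R, R[Y])$, naturally in $R$ and $Y$.
\item If $E$ is rational, then $G_E(Y)$ is local with respect to rational homology.
\end{enumerate}
\end{lemma}

\begin{proof}
We can write $\Oinf E = \Map_\cC(\one, \Phi(-))$ for a symmetric monoidal functor $\Phi$ from $\cD$ to a presentably symmetric monoidal $\infty$-category $\cC$.
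For the first three corners of \eqref{e:coefficients} take $R$-modules, complete $R$-modules, and $(\Q \ot R)$-modules.
For the last, take $\Q$-modules in the Ind-completion of the complete $R$-modules, formed in a larger universe.
This works because the unit of the Ind-completion is compact.

The functor $\Map_\cC(\one,-)$ has a symmetric monoidal left adjoint, so the adjunction passes to lax symmetric monoidal functors on $\Fin^\op$.
These contain the symmetric monoidal ones as a full subcategory.
Hence
\[
G_E(Y) \simeq \Map_{\cCAlg(\cC)}(\one, \Phi\Z[Y]).
\]
This proves (2), and also (1) because $\ot$ is the product of coalgebras.

For (3), note that $\Map(B, \Gamma P) \simeq \Gamma(\Map(B, P(-)))$ for any space $B$, and that the values of $P_E(Y)$ are local.
\end{proof}

Under (2), the map $\eta$ is the unit of the adjunction, and $u$ sends a coalgebra map to its underlying element.

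\subsection{Fibrations, towers and components}

\begin{lemma}\label{l:limits}
Let $E$ be a coefficient functor.
\begin{enumerate}
\item $G_E$ preserves fiber sequences $Y' \to Y \to B$ in which $B$ is simply connected or discrete.
\item $G_E(Y) \simeq \lim_m G_E(\tau_{\leq m} Y)$.
\item If $R$ is a commutative ring with exactly two idempotents, then $G_R$ preserves coproducts.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $Y'$ is the totalization of the usual cosimplicial space $Y \times B^\bullet$.
We claim that
\begin{equation}\label{e:EM}
E(\Z[Y']) \simeq \Tot E(\Z[Y \times B^\bullet]).
\end{equation}
Applied to the powers $Y^I \to B^I$, this gives $P_E(Y') \simeq \Tot P_E(Y \times B^\bullet)$.
By Lemma~\ref{l:basic} we then have $G_E(Y') \simeq \Tot(G_E(Y) \times G_E(B)^\bullet)$, which is the required fiber.

Suppose $B$ is simply connected.
The Eilenberg--Moore theorem \cite{EM66} is \eqref{e:EM} for $E = \id$.
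The fiber of $\Tot_m \to \Tot_{m-1}$ is $\Sigma^{-m} \Z[Y] \ot \widetilde{\Z}[B]^{\ot m}$, where $\widetilde{\Z}[B]$ denotes reduced chains, so it is $m$-connective.
Since $E$ commutes with the finite limits $\Tot_m$, the claim follows from $(*)$.

Suppose $B$ is discrete with base point $b$.
Consider the projections $\Z[Y] \to \Z[Y']$ and $\Z[Y \times B^{m+1}] \to \Z[Y \times B^m]$, the latter onto the summand where the last coordinate is $b$.
They split the augmented cosimplicial object, so every functor preserves its limit.

(2) Apply $(*)$ to the towers $\Z[(\tau_{\leq m} Y)^I]$.

(3) For a set $B$, the functor $I \mapsto \Oinf R[B^I]$ takes values in sets.
So $G_R(B)$ is the set of classical group-like elements $\sum r_b [b]$.
These are the sums whose coefficients are orthogonal idempotents adding up to $1$, and therefore $G_R(B) = B$.
By (1), the fibers of $G_R(Y) \to G_R(\pi_0 Y) = \pi_0 Y$ are the values of $G_R$ on the components of $Y$.
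\end{proof}

\subsection{Reduction to Eilenberg--MacLane spaces}

Call a functor $F \colon \cN \to \cS$ \textit{admissible} if $F(*) \simeq *$, it preserves the fiber sequences $Y' \to Y \to K(M,n)$ with $n \geq 2$, and $F(Y) \simeq \lim_m F(\tau_{\leq m} Y)$.
The functors $G_E$ are admissible by Lemma~\ref{l:limits}.
So are those sending $Y$ to $Y$, $Y_\Q$ and $(\widehat{Y})_\Q$, by \S\ref{ss:spaces}.

\begin{lemma}\label{l:reduction}
Consider a natural transformation of admissible functors.
If it is an equivalence on $K(M,n)$ for all $n \geq 2$ and all free abelian groups $M$, then it is an equivalence.
If this is known only for $M$ free of finite rank, then it is an equivalence on spaces with finitely generated homotopy groups.
\end{lemma}

\begin{proof}
A free resolution $0 \to M_1 \to M_0 \to M \to 0$ exhibits $K(M,n)$ as the fiber of $K(M_1,n+1) \to K(M_0,n+1)$.
Now use fact (3) of \S\ref{ss:spaces} and pass to the limit.
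\end{proof}

\section{Chains on nilpotent spaces}

In this section we compute the corners of the square \eqref{e:fracture} on nilpotent spaces and glue them.
We do so first over $\Z$, and then over a ring designed to make $\eta$ an equivalence.

\subsection{Rational coefficients}

For a connective $V \in \cD$, let $c \colon \Z[\Oinf V] \to V$ be the counit.
It defines a natural map
\[
\lambda \colon G_E(\Oinf V) \xrightarrow{u} U_E(\Oinf V) \xrightarrow{c} \Oinf E(V),
\]
and $\lambda \eta$ is induced by the canonical map $V \to E(V)$.

\begin{proposition}\label{p:rational}
Let $E$ be a rational coefficient functor and $V = \Sigma^n M$, with $n \geq 1$ and $M$ a free abelian group of any rank.
Then $\lambda$ is an equivalence.
\end{proposition}

\begin{proof}
Write $K = \Oinf V$ and $c_r \colon \Z[K] \to \Z[K]^{\ot r} \to V^{\ot r}$ for the diagonal followed by $c^{\ot r}$.
We first show that these maps induce an equivalence
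\begin{equation}\label{e:cofree}
E(\Z[K]) \to \prod_{r \geq 0} E(V^{\ot r})^{h\sym_r}.
\end{equation}

Let $S^r(M)$ be the group of $\sym_r$-coinvariants of $\pi_{nr}(V^{\ot r})$.
The quotient map $q \colon V^{\ot r} \to \Sigma^{nr} S^r(M)$ and the norm $\nu$ satisfy $q\nu = r!$ and $\nu q = \sum_{\sigma \in \sym_r} \sigma$.
Since $E$ is additive and rational, $q$ induces an equivalence $E(V^{\ot r})^{h\sym_r} \simeq E(\Sigma^{nr} S^r(M))$.
By $(*)$ it therefore suffices to show that $E$ inverts
\[
w = (q c_r)_r \colon \Z[K] \to \prod_{r \geq 0} \Sigma^{nr} S^r(M).
\]

If $M$ has finite rank, then $H^*(K;\Q)$ is the free graded commutative algebra on $H^n(K;\Q)$.
Dually, $w$ is a rational equivalence, so each $H_i(w)$ has finite kernel and cokernel.

In general, choose a basis of $M$.
A functor $F$ from free abelian groups to abelian groups that commutes with directed unions of summands splits, naturally in $F$, as $F(M) = \bigoplus_J F_J$.
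Here $J$ runs over the finite subsets of the basis, and the cross-effect $F_J \subseteq F(\Z^J)$ is the common kernel of the maps induced by deleting one element of $J$.
For $F = H_i(K(-,n))$ the group $F_J$ is the reduced $i$-th homology of the $J$-fold smash power of $K(\Z,n)$, so it vanishes if $|J| > i$.
For $F = S^r$ it vanishes if $|J| > r$.
Hence the kernel and cokernel of $H_i(w)$ are direct sums of summands of the finite groups obtained for $M = \Z^j$ with $j \leq i$.
In particular they have bounded exponent.

Now $E$ annihilates a group of bounded exponent, since some positive integer acts on the result both as zero and invertibly.
So $E$ annihilates every truncation of the cofiber of $w$, and by $(*)$ the cofiber itself.
This proves that \eqref{e:cofree} is an equivalence.

Next let $j \colon \Fin^\simeq \to \Fin^\op$ be the inclusion of the bijections.
On both $\Fin^\simeq$ and $\Fin^\op$, Day convolution is given by
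\[
(P \circledast P')(I) = \coprod_{I = I_1 \sqcup I_2} P(I_1) \times P'(I_2).
\]
For $\Fin^\op$ this holds because a map $I \to J_1 \sqcup J_2$ is the same as a decomposition of $I$ together with maps $I_1 \to J_1$ and $I_2 \to J_2$.
Thus the restriction $j^*$ is symmetric monoidal, and its adjunction with the right Kan extension $j_*$ passes to commutative algebras.
The terminal functor on $\Fin^\simeq$ is the free commutative algebra on the functor represented by a singleton $\underline{1}$.
It follows that $\Gamma(j_* T) \simeq T(\underline{1})$ for every lax symmetric monoidal functor $T$ on $\Fin^\simeq$.

Take $T(J) = \Oinf E(V^{\ot J})$.
The tensor powers of $c$ define a map $j^* P_E(K) \to T$, and $\lambda$ is obtained by applying $\Gamma$ to its adjoint $P_E(K) \to j_* T$.
The space $(j_*T)(I)$ is the limit of $T(J)$ over the groupoid of finite sets $J$ with a map to $I$, that is,
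\[
(j_* T)(I) \simeq \Oinf \prod_{r \geq 0} E\big((V^{I})^{\ot r}\big)^{h\sym_r}.
\]
Under this identification $P_E(K)(I) \to (j_*T)(I)$ is $\Oinf$ of the map \eqref{e:cofree} for the free group $M^I$.
So $P_E(K) \simeq j_*T$, and $\lambda$ is an equivalence.
\end{proof}

For $Y \in \cN$ the map $Y \to \widehat{Y}$ is a mod $p$ homology isomorphism for every $p$.
It is therefore inverted by $G_R^\wedge$, $G_R^{\wedge\Q}$, $U_R^\wedge$ and $U_R^{\wedge\Q}$.
We obtain a natural map
\[
\widehat{\eta} \colon \widehat{Y} \to G_R^\wedge(\widehat{Y}) \simeq G_R^\wedge(Y)
\]
extending $\eta$.
For $Y = \Oinf V$ with $V = \Sigma^n M$, naturality of $\lambda$ shows that $\lambda\widehat{\eta}$ is induced by $V^\wedge \to (R \ot V)^\wedge$.

\begin{corollary}\label{c:rational}
For $Y \in \cN$, the maps $\eta \colon Y \to G^\Q(Y)$ and $\widehat{Y} \xrightarrow{\widehat{\eta}} G^\wedge(Y) \to G^{\wedge\Q}(Y)$ are rationalizations.
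\end{corollary}

\begin{proof}
By Lemma~\ref{l:basic}(3) they extend naturally over $Y_\Q$ and $(\widehat{Y})_\Q$.
If $Y = \Oinf V$ is as in Proposition~\ref{p:rational}, then $\lambda$ identifies the two given maps with those induced by $V \to \Q \ot V$ and $V^\wedge \to \Q \ot V^\wedge$.
So the extensions are equivalences in this case, and Lemma~\ref{l:reduction} applies.
\end{proof}

\subsection{Complete coefficients}

Let $W = \prod_p W(\overline{\F}_p)$ be the product of the rings of Witt vectors.
It contains $\Zh = \prod_p \Z_p$.

\begin{proposition}\label{p:complete}
For $Y \in \cN$, the map $\widehat{\eta} \colon \widehat{Y} \to G_W^\wedge(Y)$ is an equivalence.
Moreover, there is a natural equivalence $G^\wedge(Y) \simeq L\widehat{Y}$, and reduction induces an equivalence $G^\wedge(Y) \simeq \prod_p G_{\F_p}(Y)$.
\end{proposition}

\begin{proof}
Fix $p$ and write $W_m = W(\kappa)/p^m$.
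The map $W_{m+1} \to W_m$ is a square-zero extension by $\kappa$.
So $W_{m+1} \simeq W_m \times_{\kappa'} \kappa$ as $E_\infty$-algebras over $\Z$, where $\kappa \to \kappa'$ is the zero section \cite[\S7.4.1]{HA}.
This gives
\[
G_{W_{m+1}}(Y) \simeq G_{W_m}(Y) \times_{G_{\kappa'}(Y)} G_\kappa(Y) \simeq G_{W_m}(Y)
\]
by Theorem~\ref{t:p-adic}(2).
Passing to the limit over $m$ and the product over $p$ we get
\begin{equation}\label{e:reduction}
G_W^\wedge(Y) \simeq \prod_p G_{\overline{\F}_p}(Y).
\end{equation}
By Theorem~\ref{t:p-adic}(1) we have $G_{\overline{\F}_p}(Y) \simeq G_{\overline{\F}_p}(Y^\wedge_p) \simeq Y^\wedge_p$.
By naturality these equivalences identify $\widehat{\eta}$ with the identity of $\widehat{Y}$.

Let $\Z$ act on $W$ through the Frobenius of each factor.
The Artin--Schreier sequence gives $\F_p \ot N \simeq (\overline{\F}_p \ot N)^{h\Z}$ for $N \in \cD$.
Therefore $N^\wedge \simeq ((W \ot N)^\wedge)^{h\Z}$, as can be checked modulo each prime.
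It follows that
\[
G_{\F_p} \simeq (G_{\overline{\F}_p})^{h\Z} \qquad \text{and} \qquad G^\wedge \simeq (G_W^\wedge)^{h\Z}.
\]
The last assertion is now obtained by taking fixed points in \eqref{e:reduction}.
Finally, the equivalence $\widehat{Y} \to G_W^\wedge(Y)$ factors through $G^\wedge(Y)$, so it is equivariant for the trivial action on its source.
Hence $G^\wedge(Y) \simeq \widehat{Y}^{h\Z} = L\widehat{Y}$.
\end{proof}

\subsection{Integral coefficients}

Let $h = u\eta \colon Y \to \Oinf\Z[Y]$ be the Hurewicz map.

\begin{theorem}\label{t:integral}
For nilpotent spaces $Y$ there is a natural equivalence
\[
G(Y) \simeq Y \times_{\widehat{Y}} L\widehat{Y},
\]
under which $\eta$ is the inclusion of constant loops.
The projection $\rho \colon G(Y) \to Y$ satisfies $\rho\eta \simeq \id$ and $h\rho \simeq u$, naturally in $Y$.
\end{theorem}

\begin{proof}
The functors $G$, $\id$ and $Y \mapsto Y \times_{\widehat{Y}} L\widehat{Y}$ preserve coproducts, the first by Lemma~\ref{l:limits}(3).
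They are thus left Kan extended from $\cN$, and it suffices to work on $\cN$.

Consider the functor
\[
H = U^\wedge \times_{U^{\wedge\Q}} G^{\wedge\Q}
\]
and the canonical map $a \colon G^\wedge \to H$.
Using Proposition~\ref{p:complete}, regard $\ev$ as a natural map $G^\wedge(Y) \to \widehat{Y}$.
We claim that
\begin{equation}\label{e:key}
a \simeq a \circ \widehat{\eta} \circ \ev
\end{equation}
as natural transformations.

Both $G^\wedge$ and $H$ invert the completion maps, so transformations between them can be computed on the full subcategory of complete spaces.
There $G^\wedge \simeq L$ is corepresented by the completion of $S^1$.
By the Yoneda lemma, the space of natural transformations $G^\wedge \to H$ is $H(S^1)$.

Writing $\Zh_\Q = \Q \ot \Zh$, the splitting $(\varepsilon, c) \colon \Z[S^1] \simeq \Z \oplus \Sigma\Z$ gives
\[
U^\wedge(S^1) \simeq \Zh \times K(\Zh,1), \qquad U^{\wedge\Q}(S^1) \simeq \Zh_\Q \times K(\Zh_\Q,1).
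\]
By Proposition~\ref{p:rational}, the map $u$ identifies $G^{\wedge\Q}(S^1)$ with one component of the second space.
This component contains the image of the base point, so it is the one indexed by $1$.
Hence $H(S^1) \simeq K(\Zh,1)$ is connected, which proves \eqref{e:key}.

A choice of homotopy \eqref{e:key} makes $\ev \colon G^\wedge(Y) \to \widehat{Y}$ a natural map over $H(Y)$, and in particular over $G^{\wedge\Q}(Y)$.
Pulling back along $G^\Q \to G^{\wedge\Q}$ and using \eqref{e:fracture}, we obtain a factorization of $u$ as
\[
G(Y) \to \widehat{Y} \times_{G^{\wedge\Q}(Y)} G^\Q(Y) \to U^\wedge(Y) \times_{U^{\wedge\Q}(Y)} G^\Q(Y) \to U(Y).
\]
By Corollary~\ref{c:rational} and the arithmetic square, the second term is naturally equivalent to $Y$.
We define $\rho$ to be the first map.
By construction it is the base change of $\ev$ along $Y \to \widehat{Y}$, which gives the stated equivalence.

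It remains to compare some maps out of the identity functor of $\cN$.
This functor is corepresented by a point, so it has an essentially unique natural transformation to any functor $F$ with $F(*) \simeq *$.
Therefore $\eta$ is the inclusion of constant loops and $\rho\eta \simeq \id$.
Finally, we have factored $u$ as $h'\rho$ for some natural $h'$, and $h' \simeq h'\rho\eta \simeq u\eta = h$.
\end{proof}

For a coalgebra map $f \colon \Z[X] \to \Z[Y]$ with $Y$ nilpotent, let $\rho(f) \colon X \to Y$ be the composite of its adjoint $f^\flat \colon X \to G(Y)$ with $\rho$.

\begin{corollary}\label{c:mandell}
The assignment $f \mapsto \rho(f)$ is a natural retraction of
\[
\Map(X,Y) \to \Map_{\cCAlg(\cD)}(\Z[X], \Z[Y]),
\]
and $\Z[\rho(f)] \simeq f$ in $\cD$.
In particular, two nilpotent spaces are equivalent if and only if their $E_\infty$-coalgebras of integral chains are.
\end{corollary}

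\begin{proof}
Under the adjunction between $\Z[-]$ and $\Oinf$, the map in $\cD$ underlying $f$ corresponds to $u f^\flat \simeq h \rho f^\flat$.
So does $\Z[\rho(f)]$.
If $f$ is an equivalence, then $\rho(f)$ is a homology isomorphism, and hence an equivalence when $X$ is nilpotent.
\end{proof}

\subsection{Simplicial coalgebras}

A simplicial cocommutative coalgebra $C$ over $\Z$ is \textit{connected} if $C_0 \cong \Z$.
A map of these is an \textit{$\Omega$-quasi-isomorphism} if it induces a quasi-isomorphism between the cobar constructions of the normalized chains.
For a simplicial set $X$, the free modules $\Z X_n$ form a simplicial cocommutative coalgebra $\Z X$.

\begin{corollary}\label{c:rwz}
Two reduced Kan complexes $X$ and $Y$ are homotopy equivalent if and only if $\Z X$ and $\Z Y$ are connected by a zig-zag of $\Omega$-quasi-isomorphisms of degreewise flat connected simplicial cocommutative coalgebras.
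\end{corollary}

\begin{proof}
The direct implication is known \cite[\S1]{RWZ}.
For the converse we use the following results of \cite[\S\S4--6]{RWZ}.
A connected simplicial cocommutative coalgebra $C$ has a functorial fundamental bialgebra $\pi(C)$.
It also has a functorial universal cover $\widetilde{C}$, which is a simplicial cocommutative coalgebra with $\widetilde{C}_n = C_n \ot \pi(C)$ and a compatible action of $\pi(C)$.
For $C = \Z X$ these are the group ring of $\pi_1(X)$ and $\Z\widetilde{X}$ with the deck action.
An $\Omega$-quasi-isomorphism of flat coalgebras induces an isomorphism of fundamental bialgebras and a quasi-isomorphism of universal covers.

A zig-zag as in the statement therefore identifies $\pi_1(X)$ and $\pi_1(Y)$ with one group $\pi$.
It also connects $\Z\widetilde{X}$ to $\Z\widetilde{Y}$ by $\pi$-equivariant quasi-isomorphisms of flat simplicial cocommutative coalgebras.
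Flat cocommutative coalgebras are objects of $\cCAlg(\cD)$, so geometric realization yields an equivalence $f \colon \Z[\widetilde{X}] \to \Z[\widetilde{Y}]$ in $\Fun(B\pi, \cCAlg(\cD))$.
Since $\rho$ is natural, $\rho(f) \colon \widetilde{X} \to \widetilde{Y}$ is a map in $\Fun(B\pi, \cS)$.
It is an equivalence by Corollary~\ref{c:mandell}, and taking homotopy orbits gives $X \simeq Y$.
\end{proof}

\subsection{A better coefficient ring}

The free loop space in Theorem~\ref{t:integral} disappears if $\Zh$ is replaced by $W$, but then the rational corners become too large.
We look for a ring with completion $W$ for which the two rational excesses cancel.
Write $W_\Q = \Q \ot W$.

\begin{lemma}\label{l:ring}
There is a $\Q$-subalgebra $D \subset W_\Q$ with $D \cap \Zh_\Q = \Q$ and $D + \Zh_\Q = W_\Q$.
\end{lemma}

\begin{proof}
The ring $W_\Q$ has the cardinality $\mathfrak{c}$ of the continuum.
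Enumerate it as $\{w_\alpha\}_{\alpha < \mathfrak{c}}$.
We construct an increasing chain of subalgebras $D_\alpha$ with
\[
D_\alpha \cap \Zh_\Q = \Q, \qquad |D_\alpha| \leq \max(|\alpha|, \aleph_0), \qquad w_\alpha \in D_{\alpha+1} + \Zh_\Q.
\]
Their union is the required $D$.
Start with $D_0 = \Q$ and take unions at limit ordinals.
If $w = w_\alpha$ lies in $D_\alpha + \Zh_\Q$, let $D_{\alpha+1} = D_\alpha$.
Suppose it does not.

Let $f = b_d t^d + b_{d-1} t^{d-1} + \dotsb \in D_\alpha[t]$ have degree $d \geq 1$.
We claim that some coefficient of $f(w+t)$ lies outside $\Zh_\Q$.
Otherwise $b_d \in D_\alpha \cap \Zh_\Q$ is a non-zero rational number and $d\, b_d w + b_{d-1} \in \Zh_\Q$, which forces $w \in D_\alpha + \Zh_\Q$.

An element of $W_\Q$ lies in $\Zh_\Q$ exactly when its $p$-component lies in $\Q_p$ for every $p$.
So there is a prime $p(f)$ at which $f(w+t)$ defines a non-zero polynomial with coefficients in the $\Q_{p}$-vector space $W(\overline{\F}_{p})[1/p]/\Q_{p}$, where $p = p(f)$.
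This polynomial has finitely many zeros in $\Z_{p}$.

There are fewer than $\mathfrak{c}$ polynomials $f$.
For each prime $p$ we can thus choose $a_p \in \Z_p$ avoiding the zeros attached to all $f$ with $p(f) = p$.
Let $a = (a_p) \in \Zh$.
Then $f(w+a) \notin \Zh_\Q$ for every non-constant $f$, and $D_{\alpha+1} = D_\alpha[w+a]$ has the required properties.
\end{proof}

Fix such a $D$ and define $\Lambda = D \cap W$.

\begin{theorem}\label{t:ring}
If $Y$ is nilpotent and all its homotopy groups in positive degrees are finitely generated, then $\eta \colon Y \to G_\Lambda(Y)$ is an equivalence.
\end{theorem}

\begin{proof}
Since $\Zh_\Q = \Q + \Zh$ and $\Q \cap \Zh = \Z$, Lemma~\ref{l:ring} gives an exact sequence
\begin{equation}\label{e:exact}
0 \to \Z \to D \oplus \Zh \to W_\Q \to 0.
\end{equation}
We have $\Q \ot \Lambda = D$.
Also $W/\Lambda \cong W_\Q/D$ is a rational vector space, so $(\Lambda \ot N)^\wedge \simeq (W \ot N)^\wedge$ for all $N$.
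The idempotents of $W$ lie in $\Zh$, so those of $\Lambda$ lie in $D \cap \Zh = \Z$.
By Lemmas~\ref{l:limits}(3) and~\ref{l:reduction}, it therefore suffices to treat $Y = K(M,n)$ with $n \geq 2$ and $M$ free of finite rank.

By Propositions~\ref{p:rational} and~\ref{p:complete}, the square \eqref{e:fracture} exhibits $G_\Lambda(Y)$ as the pullback of
\[
K(\Zh \ot M, n) \longrightarrow K(W_\Q \ot M, n) \longleftarrow K(D \ot M, n).
\]
The description of $\lambda\widehat{\eta}$ and the naturality of $\lambda$ in $E$ show that both maps are induced by the inclusions.
By \eqref{e:exact} the pullback is a $K(M,n)$, whose $n$-th homotopy group is $M \subset D \ot M$.
The map $\eta$ induces the same inclusion $M \to D \ot M$, so it is an equivalence.
\end{proof}

No choice of ring removes the hypothesis of this theorem.

\begin{proposition}\label{p:no ring}
For every commutative ring $\k$, the map $\eta \colon Y \to G_\k(Y)$ fails to be an equivalence for at least one of the spaces $\Z/2$, $K(\Z/2,2)$ and $K(\Q,2)$.
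\end{proposition}

\begin{proof}
Suppose it is an equivalence for all three.
The set $G_\k(\Z/2)$ is in bijection with the idempotents of $\k$, so $\operatorname{Spec}\k$ is connected.
Let $K = K(\Z/2,2)$.
If $2$ were invertible in $\k$, then $G_\k(K) \simeq G_\k(*)$ would be contractible, so $2$ is not invertible.

The functors $G_\k^\wedge$ and $G_\k^{\wedge\Q}$ send $K(\Q,2)$ to a point, and $G_\k^\Q$ inverts the map $K(\Z,2) \to K(\Q,2)$.
By \eqref{e:fracture} and Proposition~\ref{p:rational} we get $G_\k(K(\Q,2)) \simeq K(\Q \ot \k, 2)$.
Hence $\Q \ot \k = \Q$.

Assume that the image of $\k$ in $\Q$ contains $1/2$.
Then $2^e m(2x-1) = 0$ for some $x \in \k$, some $e \geq 0$ and some odd integer $m$.
A prime ideal contains $2$ if and only if it does not contain $m(2x-1)$.
The primes containing $2$ thus form an open and closed subset of $\operatorname{Spec}\k$.
It is non-empty since $2$ is not invertible, and proper since $\Q \ot \k \neq 0$.
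This contradicts connectedness.

So the image of $\k$ lies in $\Z_{(2)}$, and there is a ring map $\k \to \F_2$.
By \eqref{e:fracture}, Corollary~\ref{c:rational} and Proposition~\ref{p:complete}, the composite
\[
LK \simeq G(K) \to G_\k(K) \to G_{\F_2}(K)
\]
is an equivalence.
Then $\pi_1(LK) = \Z/2$ is a retract of $\pi_1 G_\k(K) = \pi_1(K) = 0$, a contradiction.
\end{proof}

\section{Adams' model as a complete invariant}

In this section we regard Adams' model as a monoid in $\cCAlg(\cD_\k)$ and prove the theorems of the introduction.
A \textit{monoid} in an $\infty$-category with finite products means a simplicial object $A_\bullet$ whose Segal maps $A_m \to A_1^m$ are equivalences for all $m \geq 0$.

\subsection{From operadic to homotopy coherent coalgebras}

Comparisons of the following kind are studied in \cite{PRY}.
We give a direct construction using right modules over operads \cite{Fre09}, since we need integral coefficients and the compatibility with tensor products.

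\begin{lemma}\label{l:comparison}
There is a functor $F$ from flat $\cO$-coalgebras to $\cCAlg(\cD_\k)$ with the following properties.
\begin{enumerate}
\item The underlying object of $F(C)$ is naturally equivalent to $C$.
\item The counits induce an equivalence $F(C \ot C') \simeq F(C) \times F(C')$.
\item For cubical sets $K$ there is a natural equivalence $F(\chains K) \simeq \k[|K|]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an $\cO$-coalgebra $C$, the symmetric sequence $C^{\ot} \colon I \mapsto C^{\ot I}$ is a commutative algebra in right $\cO$-modules.
The composition product $M \circ M'$ is symmetric monoidal in $M$, and the total complex of a simplicial chain complex is lax symmetric monoidal through the shuffle map.
So the bar construction $B(C^\ot, \cO, \Com)$ is a commutative algebra in right $\Com$-modules.
This is the same as a lax symmetric monoidal functor $\Fin^\op \to \Ch$.

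There are natural maps of commutative algebras in right $\cO$-modules
\[
C^\ot \longleftarrow B(C^\ot, \cO, \cO) \longrightarrow B(C^\ot, \cO, \Com).
\]
The first is a quasi-isomorphism by the usual extra degeneracy.
For the second, let $M$ be any symmetric sequence.
Since $\cO(0) = \k$, we have
\[
(M \circ \cO)(I) = \bigoplus_{\mathfrak{p}} \bigoplus_{m \geq 0} M(\mathfrak{p} \sqcup \underline{m})_{\sym_m} \ot \bigotimes_{J \in \mathfrak{p}} \cO(J),
\]
where $\mathfrak{p}$ runs over the partitions of $I$ into non-empty blocks and $\underline{m} = \{1,\dots,m\}$.
Each $\cO(J) \to \k$ is a chain homotopy equivalence, so $M \circ \cO \to M \circ \Com$ is a quasi-isomorphism.
Thus the second map is one in each simplicial degree, and hence on total complexes.

Let $F(C)$ be the composite of $B(C^\ot, \cO, \Com)$ with the lax symmetric monoidal functor $\Ch \to \cD_\k$.
The zig-zag above shows that it is symmetric monoidal when $C$ is flat, so it is a coalgebra.
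It also proves (1), and shows that the coproduct and counit of $F(C)$ are homotopic to those of $C$.

Because $\cO(0) = \k$, the counit is the unique map of $\cO$-coalgebras $C \to \k$.
The map in (2) is therefore defined.
On underlying objects it is homotopic to $(\id \ot \varepsilon \ot \varepsilon \ot \id)\Delta_{C \ot C'}$, which is the identity.

A cubical set is the homotopy colimit of its cubes; see \cite[Chapter~8]{Cis06} and \cite{Mal09}.
Thus $|K| \simeq \colim_{\square^n \to K} *$, and
\[
\colim_{\square^n \to K} F(\chains \square^n) \to F(\chains K)
\]
is an equivalence, as can be checked in $\cD_\k$.
Each $F(\chains\square^n)$ is a terminal coalgebra, since its counit is an equivalence.
So the source is naturally $\k[|K|]$, proving (3).
\end{proof}

\subsection{Maps of Adams models}

Let $A$ be a flat monoidal $\cO$-coalgebra.
Since $\k$ is terminal, the bar construction $[m] \mapsto A^{\ot m}$ is a simplicial $\cO$-coalgebra.
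By Lemma~\ref{l:comparison}, applying $F$ to it gives a monoid in $\cCAlg(\cD_\k)$, which we still denote $A$.
Quasi-isomorphisms become equivalences.
Mapping spaces between monoidal $\cO$-coalgebras are taken in this $\infty$-category of monoids.

\begin{lemma}\label{l:adjunction}
For path-connected pointed spaces $X$ and $Y$ there are natural equivalences of monoids $\Ad_\k(X) \simeq \k[\Omega X]$, and of spaces
\[
\Map\big(\Ad_\k(X), \Ad_\k(Y)\big) \simeq \Map_{\Mon(\cS)}\big(\Omega X, G_\k(\Omega Y)\big).
\]
The comparison map from $\Map_*(X,Y) \simeq \Map_{\Mon(\cS)}(\Omega X, \Omega Y)$ is induced by $\eta$.
\end{lemma}

\begin{proof}
Let $K = \mathrm{Sing}^\square \Omega X$.
By \S\ref{ss:adams}, Adams' map identifies $\Ad_\k(X)$ with $\chains K$, whose bar construction is $\chains$ applied to the bar construction of $K$.
Geometric realization is monoidal and $|K| \to \Omega X$ is a weak equivalence of monoids.
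So the first equivalence follows from Lemma~\ref{l:comparison}(3).
The adjoint functors $\k[-]$ and $\Map(\k,-)$ both preserve finite products.
They therefore induce an adjunction on monoids, which gives the rest.
\end{proof}

\subsection{The main theorems}

The powers of $\Omega Y$ are nilpotent, and completion preserves finite products.
So the componentwise completion $\widehat{\Omega Y}$ is a group-like monoid, and we let $\overline{Y}$ be its classifying space.
The map $Y \to \overline{Y}$ is an isomorphism on fundamental groups and a completion on universal covers.

\begin{theorem}\label{t:main}
Let $X$ and $Y$ be path-connected pointed spaces.
\begin{enumerate}
\item There is a natural equivalence
\[
\Map\big(\Ad(X), \Ad(Y)\big) \simeq \Map_*\big(X,\, Y \times_{\overline{Y}} L\overline{Y}\big).
\]
\item Projection to $Y$ defines a retraction $f \mapsto \rho(f)$ onto $\Map_*(X,Y)$, and $f$ and $\Omega\rho(f)$ induce the same map $H_*(\Omega X) \to H_*(\Omega Y)$.
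\item $X$ and $Y$ are weakly equivalent if and only if $\Ad(X)$ and $\Ad(Y)$ are connected by a zig-zag of quasi-isomorphisms of flat monoidal $\UM$-coalgebras.
\end{enumerate}
\end{theorem}

\begin{proof}
The equivalence of Theorem~\ref{t:integral} is natural, so it can be applied in each degree of the bar construction of $\Omega Y$.
This gives equivalences of monoids
\[
G(\Omega Y) \simeq \Omega Y \times_{\widehat{\Omega Y}} L\widehat{\Omega Y} \simeq \Omega\big(Y \times_{\overline{Y}} L\overline{Y}\big),
\]
where $L\overline{Y}$ is pointed by the constant loop.
Since $X$ is connected, maps of monoids $\Omega X \to \Omega Z$ are the same as pointed maps $X \to Z$.
Now (1) follows from Lemma~\ref{l:adjunction}, and (2) from Corollary~\ref{c:mandell} applied in simplicial degree one.

A zig-zag as in (3) gives an equivalence $f \colon \Ad(X) \to \Ad(Y)$.
By (2), the map $\Omega\rho(f)$ is a homology isomorphism of nilpotent spaces, and so an equivalence.
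As $X$ and $Y$ are connected, $\rho(f)$ is an equivalence as well.
Conversely, weakly equivalent path-connected spaces are joined by a zig-zag of pointed weak equivalences.
These induce quasi-isomorphisms of Adams models, because $\theta$ is a natural quasi-isomorphism.
\end{proof}

\begin{remark*}
For $X = S^1$ and $Y = S^2$, part (1) shows that the homotopy classes of maps $\Ad(S^1) \to \Ad(S^2)$ are in bijection with $\pi_2(\overline{Y}) = \Zh$.
Only one of them comes from a continuous map.
\end{remark*}

\begin{theorem}\label{t:full}
Consider the comparison map
\[
\Map_*(X,Y) \to \Map\big(\Ad_\k(X), \Ad_\k(Y)\big)
\]
for path-connected pointed spaces $X$ and $Y$.
\begin{enumerate}
\item If $\k = \Lambda$ and $\pi_n(Y)$ is finitely generated for all $n \geq 2$, then it is an equivalence.
\item For every commutative ring $\k$, it fails to be an equivalence for $X = S^1$ and at least one of the spaces $Y = K(\Z/2,1)$, $K(\Z/2,3)$ and $K(\Q,3)$.
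\end{enumerate}
\end{theorem}

\begin{proof}
In case (1), Theorem~\ref{t:ring} shows that $\eta \colon \Omega Y \to G_\Lambda(\Omega Y)$ is an equivalence, and we conclude by Lemma~\ref{l:adjunction}.

For (2), the monoid $G_\k(\Omega Y)$ is group-like because $G_\k$ preserves finite products.
For $X = S^1$, Lemma~\ref{l:adjunction} therefore identifies the comparison map with $\eta \colon \Omega Y \to G_\k(\Omega Y)$.
The claim is then Proposition~\ref{p:no ring}.
\end{proof}

\end{document}
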